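\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Large planar steady Navier-Stokes flows under suction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We prove that the steady Navier-Stokes system outside a smooth planar obstacle of any shape has, for generic data, a solution vanishing at infinity whenever the flux into the obstacle exceeds $2\pi$. No smallness or symmetry is assumed, and the threshold does not depend on the obstacle or on the data. We first construct a flow with zero net force, whose limit at infinity is unknown. If this limit is not zero, we remove it by placing the obstacle on the rim of a very large vortex, which the suction keeps steady.

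\tableofcontents

\section{Introduction}

Let $O\subset\R^2$ be a bounded domain with smooth connected boundary, and let $\Omega=\R^2\setminus\overline O$. We study the exterior problem
\begin{equation}\tag{NS}\label{NS}
\left\{\begin{array}{ll}
-\Delta u+u\cdot\nabla u+\nabla p=f&\text{in }\Omega\\
\dv u=0&\text{in }\Omega\\
u=b&\text{on }\partial\Omega\\
u(x)\to0&\text{as }|x|\to\infty .
\end{array}\right.
\end{equation}
With $n$ the unit normal pointing into the obstacle, the strength of the suction is
\[
\gamma=\frac1{2\pi}\int_{\partial\Omega}b\cdot n .
\]
A solution of the first three lines with $\nabla u\in L^2(\Omega)$ is called a $D$-solution.

The solvability of \eqref{NS} has been an open problem since Leray \cite{Le}, even for small data; see \cite{Ga,KR}. The existence of $D$-solutions is known for $|\gamma|<1$ \cite{Le,Ru,KPR2}. After the work of Gilbarg-Weinberger \cite{GW} and Amick \cite{Am2}, Korobkov-Pileckas-Russo \cite{KPR1} proved that every $D$-solution has a limit at infinity. The difficulty is to prescribe this limit. The Dirichlet integral does not control it, and linearization at zero fails by the Stokes paradox. Finn-Smith \cite{FS} treated small nonzero limits. The zero limit has been attained under symmetry \cite{Ga2,PR}, and, in the plane without an obstacle, for forces of zero mean \cite{GKR}. For an obstacle and data without symmetry, the available results perturb the explicit flows of Hamel \cite{Ha} outside the unit disk.
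\begin{itemize}
\item Hillairet-Wittwer \cite{HW} take $\gamma=0$ and boundary data close to a fast rotation.
\item Higaki \cite{Hi1} takes $b=\alpha x^\perp-\gamma x$ with $\gamma>2$, and a small force. Flows around a circular cylinder are constructed in the same spirit by Higaki-Horiuchi \cite{HH}, Higaki \cite{Hi2} and Li-Pan \cite{LP}.
\item Guo-Hillairet \cite{GH} allow small perturbations of such $b$ if $\gamma>3/2$, or if $0\le\gamma\le3/2$ and $|\alpha|$ is large. They also prove non-uniqueness for $\gamma>2$.
\end{itemize}

These works, and in particular \cite{Hi2}, which was our starting point, suggest that suction restores the condition at infinity. Our purpose is to show that it does so far from any explicit flow, and for any obstacle. Let $\mathcal B_\gamma$ be the affine space of $b\in H^{7/2}(\partial\Omega)^2$ with flux $2\pi\gamma$. A property is called generic if it holds on a dense $G_\delta$ set.

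\begin{theorem}\label{thm.main}
Let $\gamma>1$, and let $f\in H^2(\Omega)^2$ have bounded support.
\begin{enumerate}[(1)]
\item For generic $b\in\mathcal B_\gamma$, the problem \eqref{NS} has a solution with finite Dirichlet integral.
\item Let $b\in\mathcal B_\gamma$ be arbitrary and let $D\Subset\Omega$ be any disk. For generic $f'\in H^2_0(D)^2$, the problem \eqref{NS} with data $(b,f+f')$ has a solution with finite Dirichlet integral.
\end{enumerate}
The convergence $u(x)\to0$ is uniform.
\end{theorem}

We call a $D$-solution \emph{force-free} if its total momentum flux through large circles vanishes; see \eqref{ff}. Such solutions exist for all data (Proposition \ref{prop.ff}). Theorem \ref{thm.main} is therefore a consequence of the next result. Put $\zeta(r)=r^{1-\gamma}$, $r^{-1}\log r$ or $r^{-1}$ according as $\gamma<2$, $\gamma=2$ or $\gamma>2$.

\begin{theorem}\label{thm.glue}
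For generic data in either sense of Theorem \ref{thm.main}, the following holds. If $u^0$ is a force-free $D$-solution with nonzero limit at infinity, then there are solutions $u^\nu$, $0<\nu\ll1$, of \eqref{NS} with the same data and with finite Dirichlet integral, such that $u^\nu\to u^0$ in $H^1_{\rm loc}(\overline\Omega)$ as $\nu\to0$. For some $\kappa_\nu\in\R$ they satisfy
\begin{equation}\label{asym}
\frac1{R^2}\int_{R<|x|<2R}\Big|u^\nu+\gamma\frac{x}{|x|^2}-\kappa_\nu\zeta(|x|)\frac{x^\perp}{|x|}\Big|^2dx=o(\zeta(R)^2)\quad\text{as }R\to\infty .
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Only the total flux is restricted. The data may be arbitrarily large compared with $\gamma$, and fluid may be blown out through parts of $\partial\Omega$.
\item The condition $\gamma>1$ is the one under which Hamel's swirl $r^{1-\gamma}$ decays. We prove nothing for $\gamma\le1$. We also do not know whether the exceptional sets in Theorem \ref{thm.main} are empty. Genericity is used only to make $u^0$ nondegenerate and its torque nonzero.
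\item Viewed as flows independent of a third variable, these solutions solve the cylinder problem of \cite{Hi2} for an arbitrary cross-section $O$ and large planar data.
\end{enumerate}
\end{remark}

Let us describe the construction. Suppose that $u^0\to\lambda\e_1\ne0$. We regard this uniform stream as the flow at the rim of a vortex of radius $1/\nu$. In polar coordinates scaled to the vortex, its velocity is $\lambda U(r)\e_\theta$, where
\begin{equation}\label{U}
U(r)=r\quad(r\le1),\qquad U(r)=r^{1-\gamma}\quad(r\ge1).
\end{equation}
Circles with $r<1$ do not enclose the obstacle and carry no flux, so the vorticity is constant there, as in the Prandtl-Batchelor theory \cite{Ba}. Circles with $r>1$ carry the flux $2\pi\gamma$, so the swirl is Hamel's. A net force would displace the vortex, which is why $u^0$ has to be force-free. The main task is to invert the linearization at this vortex uniformly in its Reynolds number $1/\nu$, in a norm that controls the nonlinear term and the wake of the obstacle.

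Section \ref{sec.pre} fixes the weak formulation and the function space for a uniform stream. Section \ref{sec.ff} treats force-free solutions. The linearized problem is solved in Section \ref{sec.lin} and the vortex is constructed in Section \ref{sec.vortex}. The theorems are proved in Section \ref{sec.proof}. Appendix \ref{app} contains a lemma on an ordinary differential equation.

\smallskip\noindent{\bf Notation.}
We put $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $B_R=\{|x|<R\}$. The symbols $\lesssim$ and $\approx$ denote inequality and equivalence up to constants. $C^\infty_{0,\sigma}$ is the space of smooth, compactly supported, solenoidal fields on $\R^2$. For $G=O$ or a disk, $H(G)$ is the space of solenoidal fields in $H^1(G)^2$. The mean of $\varphi$ over $O$ is $\varphi_O$.

\section{Preliminaries}\label{sec.pre}

\subsection{Weak formulation}

Fix $\gamma>1$. Choose the origin and $\rho_0,R_0$ so that $\overline{B_{\rho_0}}\subset O$ and $\overline O\cup\operatorname{supp}f\cup\overline D\subset B_{R_0/2}$. The regularized sinks
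\[
\sigma_\rho(x)=-\gamma x/\max(|x|,\rho)^2,\qquad \sigma=\sigma_{\rho_0},
\]
are gradients, and $\dv\sigma_\rho$ is supported in $\overline{B_\rho}$. We extend $b$ to $O$ by applying a bounded linear solenoidal $H^4$ extension to $b-\sigma$. Solutions are extended by $u=b$ in $O$, so that $\dv u=\dv\sigma$ in $\R^2$. For $\varphi\in C^\infty_{0,\sigma}$ set
\[
Q(u,v)(\varphi)=-\int_{\R^2}(u\otimes v+v\otimes u):\nabla\varphi,\qquad
\N(u)(\varphi)=\int_{\R^2}\nabla u:\nabla\varphi+\tfrac12Q(u,u)(\varphi).
\]
One may replace $\nabla u$ by $\nabla u+\nabla u^{\sf T}$ here. Hence $\N(u)(\varphi)$ does not depend on the values of $u$ in an open set where $\varphi$ is a rigid motion. We have $\N(\sigma_\rho)=0$, and
\begin{equation}\label{Qrot}
Q(u,v)(\varphi)=\int\big(v\dv u+(\rot v)u^\perp\big)\cdot\varphi\qquad\text{if }\rot u=\dv v=0 .
\end{equation}

A $D$-solution satisfies $\N(u)(\varphi)=\int_\Omega f\cdot\varphi$ whenever $\varphi=0$ in $O$. By elliptic regularity it is locally Lipschitz in $\R^2$. It is force-free if
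\begin{equation}\label{ff}
\N(u)(\varphi)=\int_\Omega f\cdot(\varphi-\varphi_O)\quad\text{for all }\varphi\in C^\infty_{0,\sigma}\text{ that are constant in }O .
\end{equation}
Its normalized torque is
\[
\tau(u)=-\frac1{2\pi}\N(u)(\varphi^*),\qquad\varphi^*\in C^\infty_{0,\sigma},\quad\varphi^*=x^\perp\text{ in }B_{R_0/2}.
\]
For a $D$-solution this is independent of the choice of $\varphi^*$. We fix one supported in $B_{R_0}$.

We use two known facts about an arbitrary $D$-solution $u$.
\begin{enumerate}[(A)]
\item It converges uniformly at infinity to a vector $u_\infty$ \cite{KPR1}.
\item If $u_\infty=\lambda\e_1\neq0$, then $u-u_\infty\in L^q(\Omega)$ for $q>3$ and $\partial_1u\in L^q(\Omega)$ for $q>1$. See Sazonov \cite{Sa} and \cite[Sections XII.7 and XII.8]{Ga}.
\end{enumerate}

\subsection{Function spaces}

The following lemma will serve both for a uniform stream and for the vortex. It concerns solenoidal fields that are single Fourier modes, either in $\theta$ on the annulus $\{1<r<2\}$, or in $x_1$ on $\R^2$. Norms and integrals are taken in the remaining variable. We assume $\Lambda\gtrsim1$ on the annulus and $\Lambda=1$ on $\R^2$.

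\begin{lemma}\label{lem.triad}
Let $v^1,v^2,v^3$ have nonzero frequencies $k_1,k_2,k_3$ with sum zero and $|k_2|\le|k_3|$. Let $k_-$ and $k_+$ be the least and the largest of the $|k_j|$. If $\|\nabla v^j\|_2^2+\Lambda|k_j|\|v^j\|_2^2\le1$ for each $j$, then
\[
\Lambda\int|(v^1\cdot\nabla v^2)\cdot v^3|\lesssim(k_-k_+)^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $v$ be one of the fields, $k$ its frequency, $v_\nu$ its component across the stream ($v_r$ or $v_2$), and $H_k=(k^2+\Lambda|k|)^{1/2}$. One-dimensional interpolation and $\dv v=0$ give
\begin{equation}\label{mode}
\|v\|_2\lesssim H_k^{-1},\qquad\|v\|_\infty\lesssim H_k^{-1/2},\qquad\|v_\nu\|_\infty\lesssim|k|^{1/2}\|v\|_2\lesssim\Lambda^{-1/2}.
\end{equation}
Since $|k_3|\ge k_+/2$, the derivative across the stream contributes at most $C\Lambda^{1/2}H_{k_+}^{-1}\le Ck_+^{-1/2}$. For the other derivative we put the lowest mode in $L^\infty$, and obtain
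\[
\Lambda k_+H_{k_+}^{-2}H_{k_-}^{-1/2}\le\Lambda^{3/4}(k_++\Lambda)^{-1}k_-^{-1/4}\le(k_-k_+)^{-1/4}.\qedhere
\]
\end{proof}

This bound can be summed:
\begin{equation}\label{sum}
\sum_{k_1+k_2+k_3=0}(k_-k_+)^{-1/4}|a^1_{k_1}a^2_{k_2}a^3_{k_3}|\lesssim\|a^1\|_2\|a^2\|_2\|a^3\|_2,
\end{equation}
and likewise with integrals. Indeed, on the dyadic block $k_-\approx K_-$, $k_+\approx K_+$, Young's inequality gives the factor $(K_-/K_+)^{1/4}$. One sums over $K_-\lesssim K_+$ and then applies the Cauchy-Schwarz inequality to the two high frequencies.

Let $X$ be the completion of $C^\infty_{0,\sigma}$ in the norm
\[
\|z\|_X^2=\int(|\xi|^2+|\xi_1|)|\hat z|^2d\xi\approx\|\nabla z\|_2^2+\iint\frac{|z(x+t\e_1)-z(x)|^2}{t^2}\,dx\,dt .
\]
The use of half a derivative along the stream follows a classical device for parabolic equations \cite{Ka}. For $\lambda>0$, the Oseen operator $A_\lambda=-\Delta+\lambda\partial_1$ is an isomorphism from $X$ to $X'$.

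\begin{lemma}\label{lem.X}
\begin{enumerate}[(1)]
\item $d^{-2}\int_{B_d}|z|^2\lesssim d^{-2/3}\|z\|_X^2$ for $d\ge1$.
\item A solenoidal $z\in H^1_{\rm loc}$ belongs to $X$ if the above norm is finite and $d^{-2}\int_{B_d}|z|^2\to0$. This is the case if $\nabla z\in L^2$, $z\in L^4$ and $\partial_1z\in L^{4/3}$.
\item $Q:X\times X\to X'$ is bounded, and $\|Q(\sigma_\rho,z)\|_{X'}\lesssim\rho^{-1/3}\|z\|_X$ for $\rho\ge1$. The operators $Q(\sigma_\rho,\cdot)$, $\rho>0$, and $Q(z,\cdot)$, $z\in X$, are compact from $X$ to $X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{mode}, the part of $z$ with $|\xi_1|\le K$ has $L^\infty$ norm $\lesssim K^{1/4}\|z\|_X$. The rest has $L^2$ norm $\lesssim K^{-1/2}\|z\|_X$. Take $K=d^{-4/3}$.

(2) The restriction of $\hat z$ to $\xi\neq0$ defines an element of $X$. It differs from $z$ by a constant, which vanishes by (1). For the last claim, the $L^4$ boundedness of the Hilbert transform in $x_1$ gives $\int|\xi_1||\hat z|^2\lesssim\|z\|_4\|\partial_1z\|_{4/3}$.

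(3) The form $\int(v^1\cdot\nabla v^2)\cdot v^3$ is antisymmetric in $v^2,v^3$. So Lemma \ref{lem.triad} applies to every triple of frequencies, and \eqref{sum} bounds $Q$. By (1), $\int_{|x|>d}|x|^{-2}|z|^2\lesssim d^{-2/3}\|z\|_X^2$. This gives the second bound and, with Rellich's theorem, the compactness of $Q(\sigma_\rho,\cdot)$. For $Q(z,\cdot)$, approximate $z$ in $X$ by elements of $C^\infty_{0,\sigma}$.
\end{proof}

For $z\in X$ we thus have, in $X'$,
\begin{equation}\label{flat}
\N(\lambda\e_1+\sigma_\rho+z)=\lambda(\dv\sigma_\rho)\e_1+A_\lambda z+Q(\sigma_\rho,z)+\tfrac12Q(z,z).
\end{equation}

\section{Force-free solutions}\label{sec.ff}

\subsection{Existence}

\begin{proposition}\label{prop.ff}
For all $b\in\mathcal B_\gamma$ and all $f\in H^2(\Omega)^2$ of bounded support, there is a force-free $D$-solution.
\end{proposition}

We approximate $\Omega$ by $G=T_R\setminus\overline O$, where $T_R=\R^2/(2R\mathbb Z)^2$ is a large torus. The fluid removed by the obstacle is returned by a uniform source. For $0\le t\le1$ consider
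\begin{equation}\label{torus}
-\Delta u+u\cdot\nabla u+cu+\nabla p=tf,\quad\dv u=s\ \text{ in }G,\qquad u=tb\ \text{ on }\partial\Omega,
\end{equation}
where
\[
s=\frac{2\pi\gamma t}{|G|},\qquad c=s\min\{1,(M(u)\log R-1)^+\},\qquad M(u)=\frac1{|G|}\int_G\min(|u|^2,1).
\]
When $c=s$, the source brings in no momentum. The damping is reduced only when $u$ is small on most of the torus.

\begin{lemma}\label{lem.apriori}
There are $R_1,C$ such that $\|\nabla u\|_{L^2(G)}\le C$ for all solutions of \eqref{torus} with $R\ge R_1$ and $0\le t\le1$.
\end{lemma}

\begin{proof}
We follow Leray in arguing by contradiction. Suppose that $\delta=\|\nabla u\|_2\to\infty$ along a sequence of solutions. Normalize $p$ to have mean zero on $\partial\Omega$. The head pressure $\Phi=p+|u|^2/2$ satisfies
\begin{equation}\label{head}
\Delta\Phi-u\cdot\nabla\Phi=(\rot u)^2+c|u|^2-cs+t(\dv f-f\cdot u).
\end{equation}

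\emph{Step 1: $\Phi$ is large somewhere.} By local estimates for the Stokes system, $u/\delta$ and $p/\delta^2$ are bounded in $H^1$ and $W^{1,3/2}$, respectively, on $\Omega\cap B_{3R_0}$. Their weak limits $v,q$ along a subsequence satisfy $v\cdot\nabla v+\nabla q=0$ and $v|_{\partial\Omega}=0$.

Let $\Sigma_d$ be the curve at distance $d$ from $\partial\Omega$. By Hardy's inequality, $\int_{\Sigma_d}(|\nabla q|+|v||\nabla v|+|v|^2)$ is integrable near $d=0$ with the weight $1/d$. Hence $q|_{\partial\Omega}=0$, as in \cite{KP,Am1}, and $\max_{\Sigma_d}(|q|+|v|^2)$ is as small as we wish for a set of arbitrarily small $d$ of positive measure. Moreover $\Phi/\delta^2$ converges in $L^3$ and is bounded in $W^{1,3/2}$. So a subsequence converges uniformly on almost every $\Sigma_d$. With $\varepsilon=1/(16\pi\gamma)$, we can therefore fix $\Sigma=\Sigma_d\subset B_{R_0}$ such that eventually
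\[
N_0:=\max_\Sigma\Phi\le\varepsilon\delta^2,\qquad\int_{G\setminus G'}|\Phi|\le\varepsilon\delta^2,
\]
where $G'$ is the closed part of $G$ outside $\Sigma$.

Let $\tilde b$ be $t$ times a fixed $C^1$ extension of $b$ supported in $B_{R_0}$. Testing \eqref{torus} with $u-\tilde b$ gives
\[
\delta^2+c\int_G|u|^2=s\int_G\Phi+\int_G\big((u\cdot\nabla u)\cdot\tilde b-p\dv\tilde b\big)+O(\delta).
\]
The last integral is $o(\delta^2)$, by the Euler equation and $q|_{\partial\Omega}=0$. Since $s|G|\le2\pi\gamma$, we find that $N:=\max_{G'}\Phi\ge2\varepsilon\delta^2$. Thus
\begin{equation}\label{gap}
N-N_0\ge\varepsilon\delta^2 .
\end{equation}

\emph{Step 2: $\Phi(x_*)\ge N-1$ at some $x_*\in G'\cap\overline{B_{R_0}}$.} Suppose not. If $c=0$, this contradicts the maximum principle for \eqref{head}. Let $c>0$. For $0<\alpha\le1$ the set $E_\alpha=\{x\in G':\Phi>N-\alpha\}$ stays away from $\overline{B_{R_0}}$. Integrating \eqref{head} over it gives, for almost every $\alpha$,
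\begin{equation}\label{level}
\int_{\partial E_\alpha}|\nabla\Phi|+c\int_{E_\alpha}|u|^2\le s(c+\alpha)|E_\alpha| .
\end{equation}
Put $\mu(\alpha)=|E_\alpha|/|T_R|$. As in \cite{Ta}, the isoperimetric inequality on $T_R$ and the coarea formula yield
\[
|T_R|\mu(1-\mu)\lesssim|\partial E_\alpha|^2\le|T_R|\mu'\int_{\partial E_\alpha}|\nabla\Phi|\lesssim|T_R|\mu'\mu\,(c+\alpha).
\]
Hence $1-\mu(\alpha)\le(1+\alpha/c)^{-c_1}$ with $c_1=c_1(\gamma)>0$. Take $\alpha=cR\le1$ and use \eqref{level} again. We get $M(u)\lesssim R^{-c_1}+R^{-1}$. If $R_1$ is large, this forces $c=0$, a contradiction.

\emph{Step 3: $N-N_0\lesssim\delta$.} Put $\Pi=N-\Phi+\delta$ and $\Pi_0=N-N_0+\delta$. Then $\Pi\ge\delta$ in $G'$, $\Pi\ge\Pi_0$ on $\Sigma$, and
\[
-\Delta\Pi+u\cdot\nabla\Pi\ge-j,\qquad j=s^2+|\dv f|+|f||u|,\qquad\|j\|_1+\|j\|_2\lesssim\delta .
\]
Test with $(1/\Pi-1/\Pi_0)^+$. The drift term equals $s\int_{G'}\int_\Pi^\infty(1/a-1/\Pi_0)^+da\,dx$. So the function $\xi=\log^+(\Pi_0/\Pi)$, extended by zero inside $\Sigma$, satisfies
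\begin{equation}\label{logest}
\|\nabla\xi\|_2^2\lesssim1+\log(\Pi_0/\delta).
\end{equation}

Let $C_1>2$, and let $E$ be the component of $\{\Pi<C_1\delta\}$ containing $x_*$. By \eqref{gap} it does not reach $\Sigma$. Suppose that $E\subset B_{2R_0}$. Then Stampacchia's truncation argument for $w=C_1\delta-\Pi$ gives $w\lesssim\|j\|_2$ in $E$. The constant is independent of $u$, because the drift contributes only $-\frac s2\int((w-k)^+)^2$, which Poincar\'e's inequality absorbs. But $w(x_*)\ge(C_1-2)\delta$, so this is impossible for a large fixed $C_1$.

Consequently every circle $|x|=r$ with $R_0<r<2R_0$ contains a point where $\xi\ge\log(\Pi_0/(C_1\delta))$. Since $\xi=0$ in $O$, the Sobolev inequality on circles and Poincar\'e's inequality give $\log(\Pi_0/(C_1\delta))\lesssim\|\nabla\xi\|_2$. With \eqref{logest} this implies $\Pi_0\lesssim\delta$, contrary to \eqref{gap}.
\end{proof}

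\begin{proof}[Proof of Proposition \ref{prop.ff}]
Inverting the Stokes system turns \eqref{torus} into a fixed point problem for a compact homotopy in $H^1(G)^2$. At $t=0$ the map is quadratic, and its only fixed point is $0$, of index one. By Lemma \ref{lem.apriori} and the Leray-Schauder theorem, there is a solution $u_R$ at $t=1$. Along a sequence $R\to\infty$, $u_R$ converges weakly in $H^1_{\rm loc}$ to some $u$ with $\nabla u\in L^2$. If $\varphi\in C^\infty_{0,\sigma}$ is constant in $O$, testing with the periodic field $\varphi-\varphi_O$ gives
\[
\N(u_R)(\varphi)=\int_G\big(f+(s-c)u_R\big)\cdot(\varphi-\varphi_O).
\]
It remains to show that $(s-c)\int_G|u_R|\to0$. We may assume $c\neq s$, so that $M(u_R)\le2/\log R$. Then $u_R\to0$ in measure with respect to $dx/|G|$. By Poincar\'e's inequality its variance is bounded. So it is bounded in $L^2(dx/|G|)$, and tends to zero in $L^1(dx/|G|)$.
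\end{proof}

\subsection{Generic nondegeneracy}

The direction of $u_\infty$ is an unknown, which we fix by a change of variables. Let $\mathsf R_\beta$ be the rotation by the angle $\beta$. Let $\Theta_\beta(x)=\mathsf R_{\beta\eta(|x|)}x$, where $\eta$ is smooth, $\eta=0$ on $[0,R_0]$ and $\eta=1$ on $[2R_0,\infty)$. This map preserves area. Put
\[
P_\beta v=(D\Theta_\beta\,v)\circ\Theta_\beta^{-1},\qquad J_\beta\varphi=P_\beta(\varphi-\varphi_O)+\mathsf R_\beta\varphi_O .
\]
Then $J_\beta$ is a bijection of $C^\infty_{0,\sigma}$ that preserves the fields constant in $O$. By rotation invariance,
\[
\mathcal C(v,\beta)(\varphi)=\N(P_\beta v)(J_\beta\varphi)-\N(v)(\varphi)-\int_\Omega f\cdot(\varphi-\varphi_O)
\]
is an integral over $B_{2R_0}$ only. As a functional on $H(B_{2R_0})$ it vanishes on constants, and it depends smoothly on $v\in H^1(B_{2R_0})^2$ and $\beta$.

Let $X_0$ and $X_1$ be the subspaces of $X$ of fields that vanish, respectively are constant, in $O$. Define the smooth map $\G:X\times(0,\infty)\times\R\to H(O)\times X_1'$ by
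\[
\G(z,\lambda,\beta)=\big((v-b)|_O,\ [\N(v)+\mathcal C(v,\beta)]|_{X_1}\big),\qquad v=\lambda\e_1+\sigma+z .
\]
By (A), (B) and Lemma \ref{lem.X}, the force-free $D$-solutions with $u_\infty\ne0$ are exactly the fields $u=P_\beta v$ given by zeros of $\G$.

\begin{proposition}\label{prop.gen}
For generic data in either sense of Theorem \ref{thm.main}, $D\G$ is an isomorphism and $\tau(u)\ne0$ at every zero of $\G$.
\end{proposition}

\begin{proof}
We use the Sard-Smale theorem \cite{Sm}, as Foias-Temam \cite{FT} did in bounded domains.

\emph{Step 1: $D\G$ is Fredholm of index zero.} Let $\mu\in H(O)'\subset X'$ and $z=A_\lambda^{-1}\mu$. Then $\mu(z)=\|\nabla z\|_2^2$. Testing with compactly supported extensions of elements of $H(O)$ gives $\|\mu\|\lesssim\|\nabla z\|_2$. By the Lax-Milgram lemma, $\mu\mapsto z|_O$ is an isomorphism. Equivalently, $z\mapsto(z|_O,A_\lambda z|_{X_0})$ is an isomorphism onto $H(O)\times X_0'$. Since $X_0$ has codimension two in $X_1$, \eqref{flat} and Lemma \ref{lem.X} show that $D_z\G$ has index $-2$ when $\beta=0$. For other $\beta$, the maps $P_\beta$, $J_\beta$ and a rotation reduce $D_z\G$ to this case for a rotated obstacle. The variables $\lambda,\beta$ raise the index to zero.

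\emph{Step 2: transversality.} We claim that at a zero of $\G$ the derivative of $(\G,\tau)$ with respect to the unknowns and the data is onto. Its range is closed, by Step 1. Let $(\mu,\varphi,a)\in H(O)'\times X_1\times\R$ annihilate it, and put $\phi=J_\beta\varphi-a\varphi^*/2\pi$. This field is a rigid motion in $O$. Variations of $z$ supported in $\Omega$ give
\begin{equation}\label{adj}
-\Delta\phi-(\nabla\phi+\nabla\phi^{\sf T})u+\nabla q=0,\qquad\dv\phi=0
\end{equation}
in $\Omega$. In case (1) we may also vary $z$ and $b$ together, keeping $v=b$ in $O$. Then \eqref{adj} holds in $\R^2$. In case (2), variations of $f'$ show that $\phi$ is a rigid motion in $D$.

Rigid motions solve \eqref{adj}. Subtracting one, we obtain a solution $\tilde\phi$ that vanishes in an open set. As $u$ is locally Lipschitz, $w=(\tilde\phi,\rot\tilde\phi)$ belongs to $H^2_{\rm loc}$ and satisfies $|\Delta w|\lesssim|\nabla w|$ locally. By unique continuation \cite{Ar}, $\phi$ is a rigid motion in $\Omega$. Lemma \ref{lem.X}(1) then gives $\phi=0$ in $\Omega$, hence also in $O$. Therefore $a=0$ and $\varphi=0$, and finally $\mu=0$.

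By the parametric Sard-Smale theorem, $0$ is a regular value of both $\G$ and $(\G,\tau)$ for generic data. The second map has index $-1$, so it then has no zeros.
\end{proof}

\section{Linearized problem}\label{sec.lin}

In this section and the next there is no obstacle. For small $\nu>0$ we use the variable
\[
y=y_0+\nu x,\qquad y_0=(0,-1),
\]
and its polar coordinates $(r,\theta)$. Thus $\e_\theta(y_0)=\e_1$. Velocities are not rescaled, so the Dirichlet form is unchanged, while $Q(u,v)(\varphi)=-\nu^{-1}\int(u\otimes v+v\otimes u):\nabla_y\varphi\,dy$. Derivatives and integrals now refer to $y$ unless stated otherwise. Implicit constants are independent of $\nu$.

With $U$ as in \eqref{U}, let
\[
Z(r)=1_{r>1}\,U(r)\int_1^rt^{\gamma-3}dt,\qquad S=\lambda U+\nu\tau Z,\qquad V=S\e_\theta,\qquad\bar\sigma=-1_{r>1}\,\nu\gamma\,y/r^2 .
\]
Here $\lambda,\tau$ range over a compact subset of $(0,\infty)$. The term $\nu\tau Z$ will carry the torque to infinity. The field $\bar\sigma$ is the angular average of a point sink at $y_0$. We study
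\[
\LL v=-\Delta v+Q(V+\bar\sigma,v).
\]

\subsection{Weighted spaces}

Define
\[
\fa=\frac{U+\nu Z}{r}\approx\frac Sr,\qquad\ell=\max(r,\sqrt\nu),\qquad
m=\begin{cases}\ell^{-3}&(r\le1)\\ \min(r^{\gamma-1},\nu^{-1})/\fa&(r\ge1).\end{cases}
\]
For $r\ge1$, $\fa$ is comparable to $r^{-\gamma}$, $r^{-2}(1+\nu\log r)$ or $r^{-\gamma}+\nu r^{-2}$ according as $\gamma<2$, $\gamma=2$ or $\gamma>2$. The local Reynolds number $\Lambda$ and the weight satisfy
\begin{equation}\label{weights}
\Lambda:=\fa\ell^2/\nu\gtrsim1,\qquad m\,\fa^2\ell^2\gtrsim1 .
\end{equation}
If $\gamma>2$, then $\Lambda$ falls to order one at the radius $r_*=\nu^{-1/(\gamma-2)}$. If $\gamma\le2$, we put $r_*=\infty$.

Expand a solenoidal field in angular Fourier modes of its polar components:
\[
v=v_0+v_{\ne},\qquad v_0=z(r)\e_\theta,\qquad v_{\ne}=\sum_{n\ne0}v_n,\qquad v_n=\nabla^\perp(\psi_n(r)e^{in\theta}).
\]
Set $h_v=U(z/U)'$, $k_v=r(z/r)'$, and
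\[
\|v_{\ne}\|_\pm^2=\sum_{n\ne0}\int m^{\pm1}\Big(|\nabla v_n|^2+\frac{|n|\fa}{\nu}|v_n|^2\Big).
\]
Replacing $\nabla v_n$ by $\rot v_n$ gives an equivalent norm. To see this, smooth the weight and use $\Lambda\gtrsim1$ together with the identity $|\nabla v|^2-|\rot v|^2=\dv\dv(v\otimes\bar v)$. The spaces $\X$ of unknowns and $\Y$ of test fields have the norms
\[
\|v\|_\X^2=\int mh_v^2+\|v_{\ne}\|_+^2,\qquad\|\varphi\|_\Y^2=\int m^{-1}k_\varphi^2+\|\varphi_{\ne}\|_-^2 .
\]
For the nonzero modes we take completions of smooth compactly supported fields. The functions $h_v$ and $k_\varphi$ range over the whole weighted $L^2$ spaces, and $\varphi_0$ is identified with $k_\varphi$. In $\X$ we impose
\begin{equation}\label{normal}
z(1)=0,\qquad\psi_{\pm1}(\sqrt\nu)=0,
\end{equation}
which fixes the amplitude and the center of the vortex. Constant fields belong to $\Y$, as limits of their solenoidal cut-offs, because $\int\fa/m<\infty$. We let $\Y^*$ be the space of bounded functionals on $\Y$ that vanish on constants.

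For $v\in\X$ we have $z=U\int_1^rh_v/U$. The Cauchy-Schwarz inequality and direct integration of the weights give
\begin{equation}\label{zero}
|v_0|\lesssim U\Big|\int_1^r\frac{dt}{t\,mU^2}\Big|^{1/2}\|v\|_\X\lesssim\fa\ell\|v\|_\X,\qquad|\nabla v_0|\lesssim h_v^*+\fa\|v\|_\X .
\end{equation}
Here $h_v^*=|h_v|+1_{r<\sqrt\nu}|z/r-z(\sqrt\nu)/\sqrt\nu|$. Hardy's inequality gives $\int m(h^*_v)^2\lesssim\|v\|_\X^2$.

\begin{proposition}\label{prop.lin}
For small $\nu$, $\LL:\X\to\Y^*$ is an isomorphism. The norms of $\LL$ and $\LL^{-1}$ are bounded uniformly in $\nu,\lambda,\tau$.
\end{proposition}

The operator preserves each mode. On the zero mode it is an isometric isomorphism, because
\begin{equation}\label{L0}
(\LL v_0)(\varphi_0)=\int\big(r(z/r)'+1_{r>1}\gamma z/r\big)k_\varphi=\int h_vk_\varphi .
\end{equation}

\subsection{Estimate of the nonzero modes}

It suffices to consider $n\ge1$. We identify $v=\nabla^\perp(\psi e^{in\theta})$ and $\varphi=\nabla^\perp(\chi e^{in\theta})$ with $\psi$ and $\chi$, and suppress the factor $e^{in\theta}$. Put $\omega=\Delta\psi$ and $\varpi=\rot V=(rS)'/r$. The form $a_n(\psi,\chi)=(\LL v)(\bar\varphi)$ is
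\begin{equation}\label{an}
a_n(\psi,\chi)=\int\omega\Delta\bar\chi-\gamma\int_{r>1}\frac{\omega\bar\chi'}r-\gamma\int_{r=1}v\cdot\bar\varphi+\frac{in}\nu\,\mathfrak r(\psi,\chi),
\end{equation}
where
\[
\mathfrak r(\psi,\chi)=\int\nabla\psi\cdot\nabla\Big(\frac{S\bar\chi}r\Big)-\int\frac\varpi r(\psi\bar\chi)'
=\int\nabla\psi\cdot\nabla\Big(\frac{S\bar\chi}r\Big)+2\pi\int_0^\infty\psi\bar\chi\,d\varpi .
\]
We have $|\varpi|+r|(S/r)'|\lesssim\fa$ and $|\psi|\le r|v|/n$. Hence $|a_n(\psi,\chi)|\lesssim\|\psi\|_+\|\chi\|_-$. By \eqref{mode}, the term on $r=1$ is $O(\sqrt\nu)\|\psi\|_+\|\chi\|_-$, and it will be absorbed without further mention. We write $\|\LL\psi\|$ for the norm dual to $\|\cdot\|_-$.

Let $\|\cdot\|_\flat=\|\cdot\|_+$ if $n\ge2$. If $n=1$, let it be the same norm with $m$ replaced by $1$ in $r\le1$. For $K>1$ put
\[
I=\{K^{-1}\le r\le K\}\cup\{K^{-1}r_*\le r\le Kr_*\},\qquad\mathcal K(\psi)^2=\frac1\nu\int_I\frac{m\fa|\psi|^2}{r^2}.
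\]
The second part of $I$ is present only if $\gamma>2$.

\begin{lemma}\label{lem.garding}
There are $n_0,K,c,C>0$ and, for each $n$ and small $\nu$, a function $T(r)$ such that
\[
\Re a_n(\psi,T\psi)\ge c\|\psi\|_\flat^2-C1_{n<n_0}\mathcal K(\psi)^2,\qquad\|T\psi\|_-\le C\|\psi\|_\flat .
\]
Multiplication by $T$ is an isomorphism between the completions for $\|\cdot\|_+$ and $\|\cdot\|_-$.
\end{lemma}

\begin{proof}
Let $t=\log r$. We take $T=e^{i\vartheta}\tilde m$, where $\tilde m$ is smooth, comparable to the weight in $\|\cdot\|_\flat$, and constant for $r\le\sqrt\nu$. The first two $t$-derivatives of $\log\tilde m$ and $\vartheta$ will be bounded. Then only the first inequality needs proof.

For large $n$ take $\vartheta=\pi/4$. The principal terms in \eqref{an} give
\[
2^{-1/2}\int\tilde m\Big(|\omega|^2+\frac{nS}{\nu r}|v|^2\Big)\approx\|\psi\|_+^2 .
\]
Using the first formula for $\mathfrak r$, the other terms are bounded by $C\int m(|\omega||v|/r+\fa|v|^2/\nu)$. Since $|v|\le r|\nabla v|/(n-1)$, this is $O(n^{-1})\|\psi\|_+^2$. This fixes $n_0$.

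Let $n<n_0$. Put $W^2=\tilde mS/r$ and $\alpha=W_t/W$. We choose $\tilde m$ constant for $r\le K\sqrt\nu$, and such that:
\begin{itemize}
\item for $r\le1/2$, $-3/2\le\alpha\le0$, with $\alpha=0$ if $n=1$;
\item for $r\ge2$, $0\le\alpha\le(\gamma-1)/2$, with $\alpha=0$ for $r\ge2\nu^{-1/(\gamma-1)}$.
\end{itemize}
The bounds on the derivatives of $\log\tilde m$ are independent of $K$. We let $\vartheta=\pi/2-\varepsilon$ for $r\le r_*/2$, and let it decrease to $\vartheta=0$ for $r\ge r_*$. We choose $\varepsilon$ small, then $K$ large, then $\nu$ small. We use the second formula for $\mathfrak r$ and split all integrals into three regions.

\emph{The region $r<r_*/K$, outside $I$.} With $\Psi=W\psi$ and $q=r^2\varpi'/S$, the integrand of $\mathfrak r(\psi,\tilde m\psi)$ with respect to $2\pi\,dt$ is
\begin{equation}\label{density}
(\Psi_t-\alpha\Psi)(\bar\Psi_t+\alpha\bar\Psi)+(n^2+q)|\Psi|^2 .
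\end{equation}
Its real part is $|\Psi_t|^2+(n^2+q-\alpha^2)|\Psi|^2$. For $r<1$ we have $q=0$ and $n^2-\alpha^2\ge1$. For $r>1$, $q$ is as close as we wish to $\gamma(\gamma-2)$, and
\[
n^2+\gamma(\gamma-2)-\alpha^2\ge\tfrac34(\gamma-1)^2 .
\]
The imaginary part of \eqref{density} enters with the factor $\sin\varepsilon$. So for small $\varepsilon$ the last term of \eqref{an} contributes at least $c\nu^{-1}\int\tilde m\fa|v|^2$. The first term contributes $\sin\varepsilon\int\tilde m|\omega|^2$. What remains is bounded by $C\int_{r>K\sqrt\nu}\tilde m|\omega||v|/r$. It is absorbed, since $\Lambda$ is arbitrarily large on this part of the region.

\emph{The region $I$.} Near $r=1$, the two principal terms control $\int(|\omega|^2+\nu^{-1}|v|^2)$. The viscous and sink errors are absorbed as before. The other terms, including the atom of $d\varpi$ at $r=1$, are bounded by $C\nu^{-1}\int|\psi|(|\psi|+|\psi'|)$, and so cost $C\mathcal K(\psi)^2$. Near $r_*$ we have $\Lambda\approx1$ and $\cos\vartheta\ge\sin\varepsilon$. The term $\int\cos\vartheta\,\tilde m|\omega|^2$ is the only one quadratic in $\psi''$. By interpolation it controls the local norm and all other terms, as well as the endpoint values of $\psi$ and $\psi'$, up to $C\mathcal K(\psi)^2$.

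\emph{The region $r>Kr_*$, when $\gamma>2$.} Here $\vartheta=\alpha=0$, so \eqref{density} is real and the last term of \eqref{an} contributes nothing. Also $\tilde m$ is a constant multiple of $r^2$, up to a relative error $O(K^{2-\gamma})$ in $C^2$ with respect to $t$. For the weight $r^2$, the first two terms of \eqref{an} give $2\pi$ times
\[
\Re\int(\psi_{tt}-n^2\psi)\big(\bar\psi_{tt}-n^2\bar\psi+(4-\gamma)\bar\psi_t+(4-2\gamma)\bar\psi\big)dt .
\]
Up to endpoint terms at $r=Kr_*$, this equals
\[
\int\big(|\psi_{tt}-n^2\psi|^2+(2\gamma-4)(|\psi_t|^2+n^2|\psi|^2)\big)dt .
\]
Since $\Lambda\approx1$, this controls the norm in the region.
\end{proof}

The weight at the center is recovered for $n=1$ by the next lemma.

\begin{lemma}\label{lem.center}
If $n=1$ and $\psi(\sqrt\nu)=0$, then $\|\psi\|_+\lesssim\|\LL\psi\|+\|\psi\|_\flat$.
\end{lemma}

\begin{proof}
Put $Y=r(\psi/r)'$ and $E=r(\chi/r)'$, so that $\omega=Y'+2Y/r$. If $\chi$ is supported in $r<1$, then
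\[
a_1(\psi,\chi)=\int(Y'+2Y/r)(\bar E'+2\bar E/r)+\frac{i\lambda}\nu\int Y\bar E .
\]
Let $\eta(r)$ be a cut-off equal to $1$ for $r\le1/4$ and to $0$ for $r\ge1/2$. Let $\tilde m$ be a smooth version of $\max(r,K\sqrt\nu)^{-3}$. Choose $E=e^{i\pi/4}\eta^2\tilde mY$ and $\chi=-r\int_r^1E(t)\,dt/t$. Put
\[
N^2=\int\eta^2\tilde m(|\omega|^2+\nu^{-1}|Y|^2).
\]
Since $|\tilde m'|\lesssim\tilde m/(K\sqrt\nu)$, for large $K$ we obtain $\Re a_1(\psi,\chi)\ge cN^2-C\|\psi\|_\flat^2$. Hardy's inequality gives $\int m^{-1}|\chi/r|^2\lesssim\int m^{-1}|E|^2$, so that $\|\chi\|_-\lesssim N+\|\psi\|_\flat$. Hence $N\lesssim\|\LL\psi\|+\|\psi\|_\flat$.

Finally, $r^2m$ is a positive power of $r$ for $r<\sqrt\nu$ and a negative power for $\sqrt\nu<r<1$. Since $\psi(\sqrt\nu)=0$, Hardy's inequality on each side gives $\int_{r<1/4}m|\psi/r|^2\lesssim\int_{r<1/4}m|Y|^2$. As $|v|\lesssim|Y|+|\psi/r|$, the lemma follows.
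\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.lin}]
Under \eqref{normal}, the two lemmas give
\[
\|\psi\|_+\lesssim\|\LL\psi\|+1_{n<n_0}\mathcal K(\psi).
\]
We claim that the last term can be dropped for small $\nu$. Otherwise there are $n<n_0$ and a sequence $\nu\to0$ along which $\lambda,\tau$ converge, $\|\psi\|_+=1$, $\|\LL\psi\|\to0$ and $\mathcal K(\psi)\gtrsim1$.

Suppose that the part of $\mathcal K(\psi)$ near $r=1$ stays away from zero. Then a subsequence of $\psi/\sqrt\nu$ converges weakly in $H^1_{\rm loc}(0,\infty)$ to some $\psi_\infty\ne0$ with
\[
\int\max(r^{-3},1)|\nabla\psi_\infty|^2<\infty .
\]
Multiplying \eqref{an} by $\sqrt\nu$, we find that $\mathfrak r(\psi_\infty,\chi)=0$ for $\chi\in C_0^\infty(0,\infty)$, now with $S=\lambda U$. This is Rayleigh's equation
\[
-\Delta\psi_\infty+1_{r>1}\gamma(\gamma-2)r^{-2}\psi_\infty=\gamma\psi_\infty\,\delta_{r=1}.
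\]
Thus $\psi_\infty$ is a multiple of the function equal to $r^n$ for $r<1$ and to $r^{-\kappa}$ for $r>1$, where $\kappa=(n^2-1+(\gamma-1)^2)^{1/2}$. The jump condition reads $n+\kappa=\gamma$, which forces $n=1$. But then the weighted integral diverges at $0$.

Hence $\gamma>2$, and the part of $\mathcal K(\psi)$ near $r_*$ stays away from zero. There $m\fa=1/\nu$. So a subsequence of $\nu^{-1}\psi(r_*r)$ converges weakly in $H^2_{\rm loc}(0,\infty)$ to a nonzero limit. By rescaling \eqref{an}, the limit solves \eqref{ode} with $\tau'=\tau/(\gamma-2)$, and it satisfies \eqref{odebound}. This contradicts Lemma \ref{lem.ode}, and proves the claim.

For fixed $\nu$, Lemma \ref{lem.garding} shows that $a_n(\cdot,T\cdot)$ is coercive up to a compact form. So each mode of $\LL$, without \eqref{normal}, is Fredholm of index zero. For $n\ge2$ it is therefore onto. For $n=1$, its restriction to $\psi(\sqrt\nu)=0$ is injective, so its range has codimension one. This range annihilates $\chi=r$, which represents the constant fields. Hence it is the whole annihilator. Together with \eqref{L0} this completes the proof.
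\end{proof}

\section{Construction of the vortex}\label{sec.vortex}

For a disk $B$ centered at $x=0$, let $\F_B$ be the space of bounded functionals on $H(B)$ that vanish on constants. It is a closed subspace of $X'$. For $g\in\F_B$ put $\tau_g=-g(x^\perp)/2\pi$. The following proposition is stated in the variable $x$.

\begin{proposition}\label{prop.vortex}
Given $\lambda_0>0$ and $\tau_0\ne0$, there is $\varepsilon>0$ with the following property. Let $\rho\ge1/\varepsilon$, $B\supset B_\rho$ and $\|z^0\|_X\le\varepsilon$. Suppose that
\[
g^0:=\N(\lambda_0\e_1+\sigma_\rho+z^0)\in\F_B,\qquad\tau_{g^0}=\tau_0 .
\]
Then there are a neighborhood $\mathcal U$ of $(g^0,\lambda_0)$ in $\F_B\times\R$ and, for all small $\nu\ge0$, smooth maps $w_\nu:\mathcal U\to H^1_{\rm loc}(\R^2)^2$ with
\[
\N(w_\nu(g,\lambda))=g,\qquad\dv w_\nu=\dv\sigma_\rho,
\]
such that the following hold.
\begin{enumerate}[(1)]
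\item $w_0=\lambda\e_1+\sigma_\rho+z(g,\lambda)$, where $z(\cdot,\lambda)$ is the inverse near $z^0$ of the map \eqref{flat}, which is a local diffeomorphism from $X$ to $X'$.
\item For $\nu>0$, $w_\nu$ has finite Dirichlet integral and satisfies \eqref{asym}.
\item $w_\nu\to w_0$ in $C^1(\mathcal U;H^1(B')^2)$ as $\nu\to0$, for every disk $B'$.
\end{enumerate}
\end{proposition}

It is essential that $\varepsilon$ does not depend on $B$. The proof uses three lemmas.

\begin{lemma}\label{lem.Q}
$|Q(u,v)(\varphi)|\lesssim\|u\|_\X\|v\|_\X\|\varphi\|_\Y$.
\end{lemma}

\begin{proof}
Divide the plane into the disk $r<\sqrt\nu$ and dyadic annuli, and rescale each piece to unit size. On a piece, the norms of the nonzero modes become $m^{\pm1/2}$ times those of Lemma \ref{lem.triad}. The factor $\nu^{-1}$ in $Q$ becomes $\ell/\nu=\Lambda/(\fa\ell)$. By \eqref{weights}, $(\fa\ell)^{-1}m^{-1/2}\lesssim1$. So it suffices to bound $\Lambda$ times the integral over each piece by the unweighted local norms. The pieces are then summed by the Cauchy-Schwarz inequality.

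Consider first three nonzero modes. Before dividing the plane, use antisymmetry to put the derivative on the lower of the two frequencies that can carry it. On annuli apply Lemma \ref{lem.triad}. On the disk $\Lambda\approx1$, and the same bound follows from $\|v^1\|_4\|\nabla v^2\|_2\|v^3\|_4\lesssim|k_3|^{-1/2}$. Then use \eqref{sum}.

Next, $Q(u,v)(\varphi_0)=-\nu^{-1}\int(u_rv_\theta+u_\theta v_r)k_\varphi$, and only nonzero modes of $u,v$ contribute. On annuli we use \eqref{mode}, with the radial component in $L^\infty$ and the other two factors in $L^2$. On the disk we use $H^1\subset L^4$.

Since $Q(u_0,v_0)=0$, by symmetry it remains to consider
\[
Q(u_{\ne},v_0)(\varphi_{\ne})=\frac1\nu\int(u_{\ne}\cdot\nabla v_0)\cdot\varphi_{\ne}-(v_0\cdot\nabla\varphi_{\ne})\cdot u_{\ne}.
\]
By \eqref{zero}, the part $r>\sqrt\nu$ is bounded by
\[
\frac C\nu\sum_{n\ne0}\int\big(|n|\fa\|v\|_\X|u_n|+|h_v||u_{n,r}|\big)|\varphi_{-n}| .
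\]
The first term is controlled directly by the norms, and the second by \eqref{mode} as before. On the disk we use \eqref{zero} and $H^1\subset L^4$.
\end{proof}

\begin{lemma}\label{lem.loc}
\begin{enumerate}[(1)]
\item $d^{-2}\int_{|x|<d}|v_{\ne}|^2dx\lesssim d^{-2/3}\|v_{\ne}\|_\pm^2$ for $1\le d\le1/(2\nu)$.
\item If $\|v_{\ne}\|_\pm\le1$ along a sequence $\nu\to0$, then a subsequence converges weakly in $H^1_{\rm loc}(dx)$ to some $z\in X$ with $\|z\|_X\lesssim1$.
\item If $z(1)=0$ and $\|z'\|_{L^2(1/2,2)}\lesssim1$, then $z(r)\e_\theta$ is $O(\sqrt\nu)$ in $H^1_{\rm loc}(dx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $1/2<r<2$ we have $m\approx1$ and $\Lambda\approx1/\nu$. By \eqref{mode}, the modes $0<|n|\le K/\nu$ have total $L^\infty$ norm $\lesssim K^{1/4}\|v_{\ne}\|_\pm$ there. The others have $L^2(dx)$ norm $\lesssim K^{-1/2}\|v_{\ne}\|_\pm$. Taking $K=d^{-4/3}$ gives (1).

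For (2), the polar components satisfy
\[
\int_{1/2<r<2}\int_{|t|<\pi/\nu}\frac{|v_{\ne}(r,\theta+\nu t)-v_{\ne}(r,\theta)|^2}{t^2}\,dt\,dx\lesssim1 .
\]
The rotation by $\nu t$ converges locally to the translation by $t\e_1$. Now use lower semicontinuity, (1), and Lemma \ref{lem.X}(2).

Finally, (3) holds because a fixed disk in $x$ has radial and angular width $O(\nu)$.
\end{proof}

\begin{lemma}\label{lem.sink}
Let $\sigma'=\sigma_\rho-\bar\sigma$, with $\rho\ge1$ fixed. As $\nu\to0$,
\begin{align*}
|Q(\sigma',v)(\varphi)|&\le(C\rho^{-1/3}+o(1))\|v\|_\X\|\varphi\|_\Y,\\
Q(\sigma',V)(\varphi)&=\lambda\int(\dv_x\sigma_\rho)\,\e_1\cdot\varphi_{\ne}\,dx+o(1)\|\varphi\|_\Y,
\end{align*}
where $C$ is independent of $\rho$.
\end{lemma}

\begin{proof}
We have $|\sigma'|\lesssim(|x|+\rho)^{-1}$ for $|y-y_0|<1/2$, and $|\sigma'|\lesssim\nu(1+r)^{-2}$ elsewhere. Since $\nu(1+r)^{-4}/\fa\to0$ uniformly, Lemma \ref{lem.loc}(1) gives
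\begin{equation}\label{s1}
\nu^{-2}\int m^{\pm1}|\sigma'|^2|v_{\ne}|^2\le(C\rho^{-2/3}+o(1))\|v_{\ne}\|_\pm^2 .
\end{equation}
Only the symmetric part of $\nabla\varphi$ enters $Q$, so this bounds $Q(\sigma',v_{\ne})$. Moreover,
\begin{equation}\label{s2}
\nu^{-1}\int m\fa|\sigma'|^2\lesssim\sqrt\nu+\int_1^\infty\min(\nu r^{\gamma-1},1)\frac{dr}{r^3}\to0 .
\end{equation}

Let $w=v_0$ or $w=V$. In $Q(\sigma',w)(\varphi_0)$ only the angular mean of $\sigma'_r$ appears. By the divergence theorem this mean is $O(\nu)$ and is supported in $|r-1|\le\nu\rho$. So this term is $O(\sqrt{\nu\rho})$ times the norms. By \eqref{Qrot} and the orthogonality of modes,
\[
Q(\sigma',w)(\varphi_{\ne})=\int(\dv_x\sigma_\rho)\,w\cdot\varphi_{\ne}\,dx+\frac1\nu\int(\rot w)\,\sigma'^\perp\cdot\varphi_{\ne}\,dy .
\]
In the first integral, $v_0\to0$ and $V\to\lambda\e_1$ locally in $x$. In the second, use $|\rot V|\lesssim\fa$ and \eqref{zero}. The part with $h^*_v$ is bounded by \eqref{s1}, applied to $\varphi_{\ne}$. The part with $\fa$ is bounded by \eqref{s2}.
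\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.vortex}]
Reflection in the $x_1$-axis changes the sign of $\tau_g$, so we may assume $\tau_0>0$. Constants in this proof depend only on $\gamma,\lambda_0,\tau_0$, unless stated otherwise.

\emph{Step 1: $\nu=0$.} By \eqref{flat} and Lemma \ref{lem.X}, there is $\varepsilon_1>0$ such that, for large $\rho$ and $\lambda$ near $\lambda_0$, the map \eqref{flat} is injective with invertible derivative on $\|z\|_X\le\varepsilon_1$. This gives (1) if $\varepsilon\ll\varepsilon_1$. Also
\begin{equation}\label{small}
\|g^0-\lambda_0(\dv\sigma_\rho)\e_1\|_{X'}\lesssim\varepsilon .
\end{equation}

\emph{Step 2: $\nu>0$.} Take $\tau=\tau_g$ in the definition of $V$, and look for $w_\nu=V+\sigma_\rho+v$ with $v\in\X$. Since $Q(V,V)=0$ and $\N(\sigma_\rho)=0$, the equation is
\begin{equation}\label{fixed}
\LL v+Q(\sigma',v)+\tfrac12Q(v,v)=\mathcal R:=g-\LL V-Q(\sigma',V).
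\end{equation}
Let $\varphi\in C^\infty_{0,\sigma}$ and $\varphi_0=\phi(r)\e_\theta$. By \eqref{L0} and $U(Z/U)'=1_{r>1}r^{-2}$,
\[
(\LL V)(\varphi)=-2\pi\nu\tau\phi(1)=g(\phi(1)y^\perp).
\]
In the last equality we used $y^\perp=\e_1+\nu x^\perp$. Hence
\[
\mathcal R(\varphi)=g(\varphi_0-\phi(1)y^\perp)+g(\varphi_{\ne})-Q(\sigma',V)(\varphi).
\]
The first term depends only on $k_\varphi$. By Lemma \ref{lem.loc}(3) it is $o(1)\|\varphi\|_\Y$. So $\mathcal R$ is a bounded functional on $\Y$. It is linear in $(g,\lambda)$, with a bound that may depend on $B$ and $\rho$ but not on $\nu$. Apply Lemma \ref{lem.loc}(2) to a sequence of almost maximizing test fields. With Lemma \ref{lem.sink} and \eqref{small}, this gives
\[
\limsup_{\nu\to0}\|\mathcal R\|\lesssim\varepsilon
\]
at $(g^0,\lambda_0)$. The same bound then holds uniformly on a small ball $\mathcal U$ around this point.

All terms of \eqref{fixed} vanish on constant fields. By density it suffices to check this when $v_{\ne}$ has compact support. For large $r$ each term is then of the form $\int M:\nabla\varphi$, where the nonzero modes of $M$ are $O(r^{-2})$. So its values on cut-offs of a constant tend to zero.

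Thus \eqref{fixed} is an equation in $\Y^*$. Let $\varepsilon$ be small, and then $\nu$ small. By Proposition \ref{prop.lin} and Lemmas \ref{lem.Q} and \ref{lem.sink}, the contraction principle gives a solution with $\|v\|_\X\lesssim\varepsilon$. The equation is quadratic in $(v,g,\lambda)$. So $v$ is smooth on $\mathcal U$, and its first two derivatives are bounded uniformly in $\nu$.

\emph{Step 3: proof of (2).} We have $m\gtrsim1$, and $\fa\in L^2(\R^2)$ because $\gamma>1$. By \eqref{zero}, the Dirichlet integral is finite. Since $m\fa\gtrsim1$, we have $v_{\ne}\in L^2(\R^2)$, so its mean square on $R<r<2R$ is $o(R^{-2})$. For the zero mode, $z/U=\int_1^rh_v/U$ converges as $r\to\infty$ if $\gamma<2$. If $\gamma\ge2$, applying the bound \eqref{zero} to the tail of this integral gives $z=o(\zeta(r))$. Together with the explicit form of $V$ and $\sigma_\rho$, this is \eqref{asym}.

\emph{Step 4: proof of (3).} Let $\nu_j\to0$ and $(g_j,\lambda_j)\in\mathcal U$. Pass to a subsequence with weak limit $(g,\lambda)$. By Lemma \ref{lem.loc}, both $w_{\nu_j}(g_j,\lambda_j)$ and $w_0(g_j,\lambda_j)$ have weak limit points in $H^1_{\rm loc}(dx)$. These are of the form $\lambda\e_1+\sigma_\rho+z$ with $\|z\|_X\le C\varepsilon\le\varepsilon_1$, and they solve $\N(w)=g$. By Step 1 they coincide.

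So the difference of the two sequences tends to zero in $L^4_{\rm loc}$. It solves a Stokes system from which $g_j$ has cancelled. The right side is the divergence of a tensor that tends to zero in $L^2_{\rm loc}$. By Caccioppoli's inequality, the difference tends to zero in $H^1_{\rm loc}$. Hence $w_\nu\to w_0$ uniformly on $\mathcal U$. The second derivatives are uniformly bounded, so the first derivatives converge uniformly after $\mathcal U$ is shrunk.
\end{proof}

\section{Proof of Theorems \ref{thm.main} and \ref{thm.glue}}\label{sec.proof}

\begin{proof}[Proof of Theorem \ref{thm.glue}]
Let the data be as in Proposition \ref{prop.gen}. Write $u^0=P_{\beta_0}v^0$ with $v^0=\lambda_0\e_1+\sigma+z$ and $z\in X$. Take $\varepsilon$ from Proposition \ref{prop.vortex}, for $\lambda_0$ and $\tau_0=\tau(u^0)\ne0$. Choose $\rho\ge1/\varepsilon$, and split $z=z^c+z^0$ with $z^c\in C^\infty_{0,\sigma}$ and $\|z^0\|_X\le\varepsilon$. Then
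\[
v^0=w^0+a,\qquad w^0=\lambda_0\e_1+\sigma_\rho+z^0,\qquad a=\sigma-\sigma_\rho+z^c .
\]
Let $B$ be a disk containing $B_\rho$, $B_{2R_0}$ and the support of $a$. The functional
\[
\mathcal E(w,\beta)=\N(w+a)-\N(w)+\mathcal C(w+a,\beta)
\]
belongs to $\F_B$. It is a smooth function of $w|_B\in H^1(B)^2$ and $\beta$.

The functional $\N(w^0)+\mathcal E(w^0,\beta_0)$ lies in the annihilator $X_1^\perp$, which is contained in $\F_B$. Therefore $g^0=\N(w^0)\in\F_B$. Outside $B$, the field $w^0$ is a rotated copy of $u^0$. Testing with an axisymmetric field equal to $x^\perp$ in $B$ thus gives $\tau_{g^0}=\tau(u^0)$. So Proposition \ref{prop.vortex} applies. Define $\G_\nu:\mathcal U\times\R\to H(O)\times(\F_B/X_1^\perp)$ by
\[
\G_\nu(g,\lambda,\beta)=\big((w_\nu+a-b)|_O,\ [g+\mathcal E(w_\nu,\beta)]|_{X_1}\big),\qquad w_\nu=w_\nu(g,\lambda).
\]
Then $\G_0(g^0,\lambda_0,\beta_0)=0$.

If $g$ is allowed to range over a neighborhood of $g^0$ in $X'$, then $\G_0$ is just $\G$ in the local coordinates of Proposition \ref{prop.vortex}(1). So its derivative is an isomorphism onto $H(O)\times X_1'$. Since $\mathcal E$ takes values in $\F_B$, a variation is mapped into $H(O)\times(\F_B/X_1^\perp)$ exactly when the variation of $g$ lies in $\F_B$. Hence $D\G_0(g^0,\lambda_0,\beta_0)$ is also an isomorphism between the smaller spaces.

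By Proposition \ref{prop.vortex}(3), $\G_\nu\to\G_0$ in $C^1$ near this point. By the contraction principle, $\G_\nu$ has for small $\nu>0$ a zero $(g_\nu,\lambda_\nu,\beta_\nu)$, which tends to $(g^0,\lambda_0,\beta_0)$. The field
\[
u^\nu=P_{\beta_\nu}\big(w_\nu(g_\nu,\lambda_\nu)+a\big)
\]
equals $b$ in $O$, is solenoidal in $\Omega$, and satisfies \eqref{ff}. By Proposition \ref{prop.vortex}(2), it is a $D$-solution and satisfies \eqref{asym}. Its uniform limit at infinity, which exists by (A), is therefore zero. Finally, $u^\nu\to u^0$ in $H^1_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Take the data as in Theorem \ref{thm.glue}, and let $u^0$ be given by Proposition \ref{prop.ff}. If its limit at infinity is zero, it solves \eqref{NS}. Otherwise, every $u^\nu$ does.
\end{proof}

\appendix
\section{Auxiliary lemma}\label{app}

The multiplier used below is the classical one of Rayleigh's stability criterion. For Hamel's swirl it also gives the viscous and suction terms a sign. We keep the conventions of Section \ref{sec.lin}.

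\begin{lemma}\label{lem.ode}
Let $\gamma>2$, $n\ge1$ and $\lambda,\tau'\in\R$. Suppose that $\psi(r)e^{in\theta}$ and $\omega=\Delta\psi$ satisfy
\begin{equation}\label{ode}
\Delta\omega+\frac\gamma r\omega'=in\Big(\big(\lambda r^{-\gamma}+\tau'r^{-2}\big)\omega-\lambda\gamma(\gamma-2)r^{-\gamma-2}\psi\Big),\qquad r>0,
\end{equation}
and
\begin{equation}\label{odebound}
\int_{\R^2}\big(|\nabla\psi|^2+\min(r^\gamma,r^2)|\omega|^2\big)<\infty .
\end{equation}
Then $\psi=0$.
\end{lemma}

\begin{proof}
By \eqref{odebound}, $\psi$ is bounded and $\liminf_{r\to\infty}|\omega|=0$. Kato's inequality gives
\[
\Big(-\partial_r^2-\frac{1+\gamma}r\partial_r+\frac{n^2}{r^2}\Big)|\omega|\le Cr^{-\gamma-2}.
\]
The operator on the left maps $r^{-\gamma}$ to $n^2r^{-\gamma-2}$. By comparison, $|\omega|\lesssim r^{-\gamma}$ for $r\ge1$. Hence $\int r^\gamma|\omega|^2<\infty$.

Let $\eta(r)$ be a cut-off equal to $1$ on $[1/M,M]$, supported in $[1/(2M),2M]$, with $|\eta'|\lesssim1/r$. Multiply \eqref{ode} by $\eta^2r^{\gamma+2}\bar\omega$, integrate, and take real parts. On the right only a multiple of $\operatorname{Im}\int\eta^2\psi\Delta\bar\psi=-\operatorname{Im}\int(\eta^2)'\psi\bar\psi'$ remains. The left side of \eqref{ode} is $r^{-\gamma}\dv(r^\gamma\nabla\omega)$. We obtain
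\[
\int r^\gamma\big(|(\eta r\omega)'|^2+(n^2-1)\eta^2|\omega|^2\big)\lesssim\int_{\operatorname{supp}\eta'}\big(r^\gamma|\omega|^2+|\nabla\psi|^2\big).
\]
The right side tends to zero as $M\to\infty$. So $r\omega$ is constant, and the decay of $\omega$ makes it zero. Then $\psi$ is a combination of $r^{\pm n}$, and \eqref{odebound} gives $\psi=0$.
\end{proof}

\end{document}
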